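\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\br}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Schr\"odinger maps near harmonic maps]{Asymptotic stability of harmonic maps under the two dimensional Schr\"odinger map flow without symmetry}
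\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger maps from $\R^2$ to $\Sp^2$ near an arbitrary nonconstant harmonic map of finite energy. No symmetry is imposed on the harmonic map or on the perturbation. If the perturbation is small in $W^{1,1}\cap H^N$, we prove that the solution is global, stays close to the given map, and splits into a harmonic map and a free wave. It converges uniformly to the limiting harmonic map at the rate $1/\log t$, and this rate is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this paper is the Schr\"odinger map equation
\begin{equation}\label{SM}
\partial_tu=u\times\Delta u,\qquad u(0)=u_0,
\end{equation}
for maps $u:\R\times\R^2\to\Sp^2\subset\R^3$. Its energy
\[
E(u)=\frac12\int_{\R^2}|\nabla u|^2\,dx
\]
is conserved and scale invariant. The stationary solutions of finite energy are the harmonic maps, known in ferromagnetism as Belavin--Polyakov solitons \cite{BP}. They minimize the energy among maps of given degree. The set of minimizers is not compact, so this implies neither their stability nor global existence for nearby data.

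Local solutions of \eqref{SM} were constructed by Sulem, Sulem and Bardos \cite{SSB}, Ding and Wang \cite{DW} and McGahagan \cite{Mc}. Near constant maps no symmetry is needed: Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT1} proved global regularity for small energy, and Li, Sun and Zhao \cite{LSZ} found the optimal decay for small localized data. For larger energy there is the continuation criterion of Dodson and Smith \cite{DS}, and there are non-scattering solutions below the energy of the first harmonic map \cite{CH,Wei}.

Near nonconstant harmonic maps, the stability theory has been developed for $k$-equivariant solutions. Gustafson, Kang and Tsai \cite{GKT} and Gustafson, Nakanishi and Tsai \cite{GNT} proved asymptotic stability in the energy space for $k\ge3$. For $k=2$, Bejenaru, Pillai and Tataru \cite{BPT} proved global existence, and stability in a slightly stronger norm. For $k=1$, Bejenaru and Tataru \cite{BT} proved instability in the energy space and stability under localized perturbations. In that class blow-up occurs arbitrarily close to the harmonic map in energy, by Merle, Rapha\"el and Rodnianski \cite{MRR} and Perelman \cite{Pe}. Further concentrating solutions were constructed recently in \cite{JXYZ,Yin}. The difficulty of removing equivariance is pointed out in \cite{BPT}. To our knowledge, no nonconstant harmonic map of the plane was known to be stable under general perturbations, even smooth ones with fixed compact support.

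More is known when the domain is the hyperbolic plane, where dispersion is stronger. Lawrie, L\"uhrmann, Oh and Shahshahani \cite{LLOS} and Li \cite{Li} proved stability of certain harmonic maps there under perturbations without symmetry. Earlier, Huang, Wang and Zhao \cite{HWZ} treated equivariant maps of the hyperbolic plane by a method that goes back to \cite{CSU,GKT,BIKT2}. They split the differential of the map into two fields $\psi^\pm$ in a moving frame. Each field solves a Schr\"odinger equation with a potential. For one of them the potential is positive, so that resolvent bounds give dispersion, and the map can be rebuilt from this field alone. We use this idea to prove asymptotic stability of every harmonic map of the Euclidean plane, with no symmetry assumption.

Throughout the paper $N=10^4$. We make no attempt to lower this number.

\begin{theorem}\label{main1}
Let $Q:\R^2\to\Sp^2$ be a nonconstant harmonic map of finite energy. There are $\eps_0,C>0$, depending on $Q$, with the following property. If $u_0:\R^2\to\Sp^2$ satisfies
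\begin{equation}\label{data}
\|u_0-Q\|_{W^{1,1}}+\|u_0-Q\|_{H^N}\le\eps\le\eps_0,
\end{equation}
then the solution of \eqref{SM} is global and
\begin{equation}\label{stab}
\sup_{t\in\R}\|u(t)-Q\|_{\dot H^1\cap W^{1,\infty}}\le C\eps^{3/5}.
\end{equation}
Moreover, there are a harmonic map $Q_+$ of the same degree and $u_+\in\dot H^1(\R^2;T_{Q(\infty)}\Sp^2)$ such that
\begin{gather}
\|u(t)-Q_+\|_{W^{1,\infty}}\le\frac{C\eps^{3/5}}{\log(2+t)}\qquad(t\ge0),\label{rate}\\
\lim_{t\to\infty}\|u(t)-Q_+-e^{it\Delta}u_+\|_{\dot H^1}=0.\label{scat}
\end{gather}
Here $i$ acts on $T_{Q(\infty)}\Sp^2$ as the cross product with $Q(\infty)$.
\end{theorem}

The symmetry $u(t,x)\mapsto-u(-t,x)$ gives the corresponding statement as $t\to-\infty$, and we only consider $t\ge0$.

To describe the convergence we introduce coordinates on the set of harmonic maps. Write $z=x_1+ix_2$ and $\R^3=\C\times\R$, and let
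\[
\Pi(w)=\frac{(2w,\,1-|w|^2)}{1+|w|^2}.
\]
A harmonic map of finite energy is the image under $\Pi$ of a rational function of $z$ or of $\bar z$ \cite{SU,EW}. Equation \eqref{SM} is invariant under reflections of the plane and rotations of the sphere. We may therefore assume that $Q=Q_{m^0}$, where for $m\in\C^{2n}$
\begin{equation}\label{Qm}
Q_m=\Pi(P/S),\qquad P=\sum_{j=1}^nm_jz^{n-j},\qquad S=z^n+\sum_{j=1}^nm_{n+j}z^{n-j}.
\end{equation}
Here $n\ge1$ is the degree, and $P,S$ are coprime for $m$ near $m^0$. The parameter $m_1$ is the coefficient of $1/z$ in $P/S$ at infinity. For $n=1$ it encodes the scale and the phase of the soliton.

\begin{theorem}\label{main2}
In the setting of Theorem \ref{main1} there is a $C^1$ curve $m(t)$ with $m(0)=m^0$ such that
\[
\|u(t)-Q_{m(t)}\|_{W^{1,\infty}}\le C\eps^{3/5}(1+t)^{-1/10},
\]
and the limit
\[
\Lambda=\lim_{t\to\infty}\big(m_1(t)-m_1^0\big)\log t
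\]
exists. For every $Q$ there are arbitrarily small perturbations $u_0-Q\in C_c^\infty$ with $\Lambda\ne0$. For these,
\[
\liminf_{t\to\infty}\ \log t\;\|u(t)-Q_+\|_{L^\infty(|x|\le1)}>0 .
\]
\end{theorem}

\begin{remark}
Smallness in the energy space cannot replace \eqref{data} in general, by the blow-up results of \cite{MRR,Pe}. Within the equivariant classes, the results of \cite{GKT,GNT,BPT,BT} allow rougher perturbations than ours.
\end{remark}

\begin{remark}
Theorem \ref{main2} shows that $Q_+$ and $Q$ have the same coefficient of $1/z$. In degree one, the scale and the phase return exactly to their initial values, and $Q_+$ is a translate of $Q$. The leading term of $\Lambda$ is given in \eqref{Lambda}.
\end{remark}

The proof follows the scheme of \cite{HWZ,BIKT2}. We express the field $\frac12(\partial_1u+u\times\partial_2u)$, which vanishes on every $Q_m$, in a frame attached to $Q_{m(t)}$. Its coordinate $\psi$ solves a magnetic Schr\"odinger equation with a positive potential. The linearization of \eqref{SM} has eigenfunctions and resonances at zero energy, but the operator in the equation for $\psi$ has neither. We prove decay for $\psi$, and we recover $u$ from $\psi$ and $m$ by solving a $\db$-equation. That equation takes the place of the radial ordinary differential equation of the equivariant theory.

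Two difficulties have to be overcome. First, the operator in the equation for $\psi$ depends on $m(t)$, and $m(t)$ converges only logarithmically. We therefore need a linear estimate which loses neither derivatives nor decay. We obtain it in $L^2_t$ with a weight in time, from H\"older bounds for the resolvent. Second, the decay obtained in this way falls just short of making $\dot m$ integrable, so it does not keep $m$ bounded. We show instead that $m$ solves a nonlocal equation with a logarithmic kernel, and we invert this equation. It is the source of the rate in \eqref{rate}.

Several ingredients have precedents. Logarithmic effects of the resonance are central in \cite{BT}. A nonlocal modulation equation of the same type appears in the work of D\'avila, del Pino and Wei \cite{DPW} on the harmonic map heat flow. Low energy resolvent expansions for planar magnetic operators are in \cite{Ko}. Correcting an energy by a local smoothing term is an idea of Doi \cite{Doi}.

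Section 2 contains notation and elementary estimates. In Section 3 we bound the higher order energies. In Section 4 we derive the equation for $\psi$ and recover the map from it. In Section 5 we prove the linear estimate, close the nonlinear estimates, and prove the two theorems.

\section{Preliminaries}

\subsection{Function spaces and basic inequalities}
We write $\partial=\frac12(\partial_1-i\partial_2)$, $\db=\frac12(\partial_1+i\partial_2)$, $\br x=(1+|x|^2)^{1/2}$ and $\br{f,g}=\int f\bar g\,dx$. The norm of $L^p(\R^2)$ is $\|\cdot\|_p$. The Beurling transform $\cB=\partial\db^{-1}$ is convolution with the principal value of $-1/(\pi z^2)$, and is bounded on $L^p$ for $1<p<\infty$. We set
\[
\|f\|_{H^{j,s}}=\|\br x^sf\|_{H^j},\qquad L^{2,s}=H^{0,s},
\]
and we fix
\[
\sigma=\tfrac54,\qquad k=N-3,\qquad\eta=10^{-3},\qquad\delta=\eta/4 .
\]
Note that $L^{2,\sigma}\subset L^1\cap L^2$ and $L^2+L^\infty\subset L^{2,-\sigma}$.

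We work on an interval $[0,t_*]$. The letters $T,T'$ denote numbers in $\{1,2,4,\dots\}$, and
\[
I_T=\{t\in[0,t_*]:\ T\le1+t<2T\}.
\]
Implicit constants may depend on $Q$. They do not depend on $t_*$, on $\eps$, or on the small number $\delta_0$ introduced in Section 4.

\begin{lemma}\label{interp}
For $q\in\{4,\infty\}$,
\begin{gather}
\|f\|_{W^{1,q}}\lesssim\|f\|_{L^2+L^q}^{1-\delta}\|f\|_{H^k}^\delta,\qquad
\|f\|_{H^{1,-\sigma}}\lesssim\|f\|_{L^{2,-\sigma}}^{1-\delta}\|f\|_{H^k}^\delta,\label{int1}\\
\|f\|_{L^2+L^4}^2\lesssim\|f\|_2\|f\|_{L^2+L^\infty}.\label{int2}
\end{gather}
\end{lemma}

\begin{proof}
Split $f$ at frequency $\lambda\ge1$. Bernstein's inequality gives
\[
\|f\|_{W^{1,q}}\lesssim\lambda^2\|f\|_{L^2+L^q}+\lambda^{2-k}\|f\|_{H^k}.
\]
Optimizing in $\lambda$ gives the first bound, since $2/k\le\delta$. The second is Sobolev interpolation for $\br x^{-\sigma}f$. For \eqref{int2} let $\mu=\|f\|_{L^2+L^\infty}\le\|f\|_2$. The part of $f$ where $|f|>4\mu$ is $O(\mu)$ in $L^2$. The rest is $O(\mu^{1/2}\|f\|_2^{1/2})$ in $L^4$.
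\end{proof}

We also need a covariant Morawetz inequality. Let $a$ be a radial function with $a'(r)=\int_0^r\br s^{-3/2}ds$. Then $\nabla a$ and $\Delta a$ are bounded, $\nabla^2a\gtrsim\br x^{-3/2}$, and $|\Delta^2a|\lesssim\br x^{-3}$.

\begin{lemma}\label{morawetz}
Let $\DD$ be a unitary connection on a line bundle over $[0,t_*]\times\R^2$, with $[\DD_\mu,\DD_\nu]=i\cF_{\mu\nu}$. Let $V$ be a section with two spatial derivatives in $L^2$ such that $\DD_tV=i\DD_l\DD_lV+R$. Then $M=\int\partial_ja\,\Im(\bar V\DD_jV)\,dx$ satisfies
\begin{multline*}
M'\ge c\int\br x^{-3/2}|\DD V|^2-C\int\big(\br x^{-3}+|\cF_{t1}|+|\cF_{t2}|\big)|V|^2\\
-C\int\Big(|\cF_{12}||V||\DD V|+|R|(|V|+|\DD V|)\Big),
\end{multline*}
where $\DD V$ is the spatial covariant gradient and $c>0$.
\end{lemma}

\begin{proof}
Commuting covariant derivatives, we find
\begin{multline*}
\partial_t\Im(\bar V\DD_jV)=-2\partial_l\Re(\overline{\DD_jV}\DD_lV)+\tfrac12\partial_j\Delta|V|^2+\Im(\bar R\,\DD_jV+\bar V\DD_jR)\\
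+O\big(|\cF_{tj}||V|^2+|\cF_{12}||V||\DD V|\big).
\end{multline*}
Multiply by $\partial_ja$ and integrate by parts.
\end{proof}

\subsection{The free Schr\"odinger equation}
In the next lemma the loss $T^\nu$ of the source does not appear in the $L^4$ bound. This is what allows us to close the cubic estimates.

\begin{lemma}\label{free}
Fix $0<\nu\le10\eta$. Let $(i\partial_t+\Delta)y=f$, with $\|y(0)\|_{L^1\cap L^2}\le1$ and $\|f\|_{L^2(I_T;L^1\cap L^2)}\le T^{-1/2+\nu}$ for all $T$. Then
\begin{gather*}
\|y\|_{L^2(I_T;L^2+L^\infty)}\lesssim T^{-1/2+\nu}\log2T,\qquad
\|y\|_{L^4(I_T;L^2+L^4)}\lesssim T^{-1/4},\\
\|y(t)\|_{L^2+L^4}\lesssim\br t^{-2/5}.
\end{gather*}
If the hypotheses hold on $[0,\infty)$, then $e^{-it\Delta}y(t)$ converges in $L^2$ as $t\to\infty$.
\end{lemma}

\begin{proof}
We use $\|e^{it\Delta}\|_{L^1\cap L^2\to L^2+L^\infty}\lesssim\br t^{-1}$. Together with \eqref{int2}, this handles the initial data. Let $y_{T'}$ be the Duhamel integral of $f\mathbf 1_{I_{T'}}$. Expanding the square of its norm gives, for every $t$,
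\begin{equation}\label{TT}
\|y_{T'}(t)\|_2^2\lesssim\iint_{I_{T'}^2}\frac{\|f(s)\|_{L^1\cap L^2}\|f(s')\|_{L^1\cap L^2}}{\br{s-s'}}\,ds\,ds'\lesssim T'^{-1+2\nu}\log2T'.
\end{equation}
The square roots of these bounds are summable, which proves the last assertion.

Let $t\in I_T$. Only $T'\le T$ contributes. If $T'\le T/4$, then $\|y_{T'}(t)\|_{L^2+L^\infty}\lesssim T^{-1}T'^\nu$. By \eqref{int2} and \eqref{TT}, also $\|y_{T'}(t)\|_{L^2+L^4}\lesssim T^{-1/2}T'^{-1/5}$. The sum over these $T'$ satisfies the three estimates.

If $T'\ge T/2$, Young's inequality in time gives the first estimate for $y_{T'}$. The third follows from \eqref{TT}. By \eqref{int2} and \eqref{TT}, the norm of $y_{T'}$ in $L^4(I_T;L^2+L^4)$ is then $O(T^{-1/2+\nu}\log2T)$, which gives the second.
\end{proof}

\subsection{A Volterra equation}
For a continuous function $f$ on $[0,t_*]$ define
\[
\|f\|_\cZ=\inf_{f=f_1+f_2'}\Big(\sup_T\,(\log2T)^2\|f_1\|_{L^1(I_T)}+\sup_t\,\br t^{1/20}|f_2(t)|\Big),
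\]
where $f_2$ is absolutely continuous. Summing over dyadic intervals gives
\begin{equation}\label{Zint}
\Big|\int_t^{t'}f\,ds\Big|\lesssim\frac{\|f\|_\cZ}{\log(2+t)},\qquad0\le t\le t'\le t_*.
\end{equation}

\begin{lemma}\label{volterra}
Let $\kappa>0$. If $y$ is continuous and
\[
y(t)+\int_0^t\frac{y(s)}{t-s-i\kappa}\,ds=f(t),
\]
then $\|y\|_\cZ\le C_\kappa\|f\|_\cZ$.
\end{lemma}

\begin{proof}
We have $y=f+K*f$, where the resolvent kernel $K$ is continuous on $[0,\infty)$. Its transform $\hat K(\omega)=\int_0^\infty e^{i\omega t}K\,dt$ equals $(1+\Sigma)^{-1}-1$, where
\[
\Sigma(\omega)=\int_0^\infty\frac{e^{i\omega t}}{t-i\kappa}\,dt=\int_0^\infty\frac{e^{-\kappa s}}{s-\omega}\,ds,\qquad\Im\omega>0 .
\]
We have $\Im\Sigma>0$ if $\Im\omega>0$ or $\omega>0$, and $\Sigma>0$ if $\omega<0$. Hence $1+\Sigma$ has no zero in the closed upper half plane. At infinity $\Sigma^{(j)}=O(|\omega|^{-1-j})$. The function $\Sigma+e^{-\kappa\omega}\log(-\omega)$ is entire. So $\hat K$ is continuous up to the real axis and lies in the Hardy space $H^2$. For small real $\omega$,
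\[
|\omega\hat K'(\omega)|+|\omega^2\hat K''(\omega)|+|\hat K(\omega)-\hat K(-\omega)|\lesssim(\log|\omega|)^{-2}.
\]
Now $2\pi itK(t)=\int e^{-i\omega t}\hat K'\,d\omega$. On $|\omega|\le1/t$ write $e^{-i\omega t}=1+O(|\omega|t)$, and on $|\omega|>1/t$ integrate by parts. This gives
\[
|K(t)|\lesssim\br t^{-1}\big(\log(2+t)\big)^{-2}.
\]

Let $f=f_1+f_2'$. If $s+s'\in I_T$, then the larger of $s,s'$ lies in $I_{T/2}\cup I_T$. Hence convolution with $K$ preserves the norm used for $f_1$, and $K$ itself is finite in that norm. Finally $K*f_2'=(K*f_2)'-f_2(0)K$, and $|K|*\br t^{-1/20}\lesssim\br t^{-1/20}$.
\end{proof}

\section{Local well-posedness and higher order energies}

We use the following form of the local theory \cite{SSB,DW,Mc}. If $\nabla u_0\in H^{N-1}$, then \eqref{SM} has a unique maximal solution with $\nabla u\in L^\infty_{\rm loc}H^{N-1}$. Its energy is conserved, and it continues as long as $\|\nabla u\|_{H^3}$ stays bounded. Under \eqref{data}, the equation then gives $u-Q\in C_tH^{N-1}\cap C^1_tH^{N-3}$.

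Near a harmonic map $\nabla u$ does not decay, and the usual energy estimate allows exponential growth. Local smoothing gives a polynomial bound whose exponent does not depend on the number of derivatives.

\begin{proposition}\label{energy}
Let $u$ be such a solution on $[0,t_*]$, with $\|\nabla u_0\|_{H^{N-1}}\lesssim1$. Suppose that
\[
|\nabla u(t,x)|^2\lesssim\br x^{-3/2}+g(t),\qquad g\ge0,\qquad\|g\|_{L^1\cap L^\infty(0,t_*)}\lesssim1 .
\]
Then $\|\nabla u(t)\|_{H^k}\lesssim\br t^{1/2}$.
\end{proposition}

\begin{proof}
Let $\DD$ be the connection on $u^*T\Sp^2$, where $i$ acts as $u\times$. Let $V_j=\DD^jdu$, with spatial derivatives only. The curvature satisfies $|\cF_{12}|\lesssim|V_0|^2$ and $|\cF_{tl}|\lesssim|V_0||V_1|$. The curvature tensor of the sphere is parallel, so differentiating \eqref{SM} gives, as in \cite{DW},
\[
|\DD_tV_j-i\DD_l\DD_lV_j|\lesssim R_j:=\sum_{j_1+j_2+j_3=j}|V_{j_1}||V_{j_2}||V_{j_3}|.
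\]
Set
\[
\cE=\sum_{l\le k}\|V_l\|_2^2,\qquad\cL_j=\sum_{l\le j}\int\br x^{-3/2}|V_l|^2dx .
\]
For compactly supported sections and $1\le l\le j$ one has
\[
\|\DD^lV\|_{2j/l}\lesssim\|V\|_\infty^{1-l/j}\|\DD^jV\|_2^{l/j}.
\]
This is the interpolation inequality of \cite[\S12]{Ha}. It is proved by integration by parts, with a constant independent of the metric connection. Apply it to a cutoff of $du$. For every unit square $\square$ with double $2\square$ we get
\[
\|R_j\|_{L^2(\square)}\lesssim\|du\|_{L^\infty(2\square)}^2\sum_{l\le j}\|V_l\|_{L^2(2\square)}.
\]
Summing over squares,
\begin{equation}\label{quartic}
\int R_j|V_l|\,dx\lesssim(\cL_j\cL_l)^{1/2}+g\cE,\qquad j,l\le k .
\end{equation}
In particular $\frac d{dt}\|V_k\|_2^2\lesssim\cL_k+g\cE$.

Let $M$ be the functional of Lemma \ref{morawetz}, summed over the components of $V_{k-1}$. The error terms in that lemma are bounded by
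\[
\cL_{k-1}+\int\Big(R_k|V_{k-1}|+R_{k-1}(|V_{k-1}|+|V_k|)\Big)dx .
\]
Integration by parts gives $\cL_{k-1}\le\mu\cL_k+C_\mu\cL_0$ for every $\mu>0$, and $\cL_0\lesssim1$ by conservation of energy. With \eqref{quartic} we obtain
\[
M'\ge c\cL_k-C-Cg\cE .
\]
Likewise $|M|\le\mu\|V_k\|_2^2+C_\mu$ and $\cE\lesssim1+\|V_k\|_2^2$. Choose $C_1$ and then $C_2$ large. Then $\tilde\cE=\|V_k\|_2^2-C_1M+C_2$ is comparable to $1+\cE$, and $\tilde\cE'\lesssim1+g\tilde\cE$. Gronwall's inequality gives $\cE\lesssim\br t$.

Finally, $\nabla^{j+1}u-V_j$ is a sum of products of at least two derivatives of $u$, of total order $j+1$, with bounded coefficients. As $\nabla u$ is bounded, the Gagliardo--Nirenberg inequality bounds its $L^2$ norm by $C\|\nabla u\|_{H^{j-1}}$. Induction on $j$ finishes the proof.
\end{proof}

\section{The gauge representation of the equation}

In this section $u$ is a solution with data \eqref{data} such that
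\begin{equation}\label{close}
\|u(t)-Q\|_\infty\le\delta_0\qquad\text{on }[0,t_*].
\end{equation}
The number $\delta_0$ is small depending on $Q$, and $\eps$ is small depending on $\delta_0$.

Let $S^0$ be the polynomial $S$ at $m=m^0$. Choose $R_0$ so that its zeros lie in $|z|<R_0/2$. Fix a smooth real function $\chi$ which is $0$ for $|z|\le R_0$ and $1$ for $|z|\ge2R_0$. For $m$ near $m^0$ put
\[
\rho=|P|^2+|S|^2,\qquad\theta=2\chi\arg(S/S^0),\qquad\Omega=\chi S^0/\overline{S^0},\qquad\chi_0=1-|\Omega|^2 .
\]
Given a $C^1$ curve $m(t)$ near $m^0$, we define $v$ by
\begin{equation}\label{defv}
u=\Pi(w),\qquad w=\frac{P+\bar Se^{i\theta}v}{S-\bar Pe^{i\theta}v}.
\end{equation}
Thus $u$ is the image of $\Pi(v)$ under a rotation which takes $\Pi(0)$ to $Q_m(x)$. This rotation is a smooth function of $(x,m)$ with bounded derivatives. In particular $|v|\approx|u-Q_m|$. With $q=P/S$, we have
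\begin{equation}\label{ext}
w=\frac{q+\bar\Omega v}{1-\bar q\,\bar\Omega v}\qquad\text{for }|z|\ge2R_0 .
\end{equation}

\subsection{The dynamic equations for $v$ and $\psi$}
We use the frame $\partial/\partial v$ of $u^*T\Sp^2$, whose length is $2/(1+|v|^2)$. Introduce the space-time one-forms
\[
A=d\theta-\frac{2\Im(\bar P\,dP+\bar S\,dS)}\rho,\qquad b=\frac{S\,dP-P\,dS}{\rho e^{i\theta}} .
\]
Differentiating \eqref{defv} shows that $du$ has the coordinate
\begin{equation}\label{Phi}
\Phi=dv+iAv+b+\bar bv^2 .
\end{equation}
The connection is $d-2\bar w\,dw/(1+|w|^2)$ in the frame $\partial/\partial w$. In our frame it becomes
\begin{equation}\label{conn}
\DD=d+iA+\Gamma,\qquad\Gamma=2\bar bv-\frac{2\bar v\,\Phi}{1+|v|^2}.
\end{equation}
These formulas also hold where $w=\infty$, since they are unchanged by a constant rotation of the target.

Subscripts $t,z,\bar z$ on a form denote its components. Since $P$ and $S$ are holomorphic in $z$ and $m$,
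\[
b=\beta\,dz+\sum_{j=1}^{2n}\dot m_jZ_j\,dt,\qquad
\beta=\frac{S\partial P-P\partial S}{\rho e^{i\theta}},\qquad
Z_j=\frac{S\partial_{m_j}P-P\partial_{m_j}S}{\rho e^{i\theta}} .
\]
Let $\nabla_A=\nabla+iA$ be the spatial covariant gradient, and let $D,\bar D$ be its $z$ and $\bar z$ components. Then $\bar Df=(\rho e^{i\theta})^{-1}\db(\rho e^{i\theta}f)$, and the adjoint of $D$ is $-\bar D$. Moreover $[D,\bar D]=2\partial\db\log\rho=2|\beta|^2$, so that
\begin{equation}\label{Hm}
H_m:=-4\bar DD=-\nabla_A^2+4|\beta|^2,\qquad\partial_1A_2-\partial_2A_1=-4|\beta|^2 .
\end{equation}
We write $H=H_{m^0}$.

The kernel of $\bar D$ in $L^4$ consists of the polynomials of degree at most $2n-1$, divided by $\rho e^{i\theta}$. Since $P$ and $S$ are coprime, the functions $Z_1,\dots,Z_{2n}$ are linearly independent. They therefore form a basis of this kernel.

Let $\cO_j$ denote a smooth function of $(x,m)$ which is $O(\br x^{-j})$ together with each of its derivatives. For $|z|\ge2R_0$,
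\[
A=-d\arg\Omega-\frac{2\Im(\bar q\,dq)}{1+|q|^2},\qquad b=\frac{\Omega\,dq}{1+|q|^2},\qquad q=\frac{m_1}z+O(|z|^{-2}).
\]
It follows that
\begin{equation}\label{coef}
\begin{gathered}
\beta,\quad Z_1-\Omega/z,\quad Z_2,\dots,Z_{2n}\quad\text{are }\cO_2,\qquad|A_t|\lesssim|\dot m|\br x^{-2},\\
\nabla_A\Omega,\quad\nabla_mA_1,\quad\nabla_mA_2\quad\text{are }\cO_3 .
\end{gathered}
\end{equation}
Hence $W_m:=H_m\Omega+\Omega\Delta$ is a first order operator with coefficients $\cO_3$. We write $W=W_{m^0}$. Since $2\sigma<3$, the operators $W_m$, $W_m^*$ and $H_m-H$ map
\begin{equation}\label{maps}
H^{1,-\sigma}\to L^{2,\sigma}\qquad\text{and}\qquad L^{2,-\sigma}\to H^{-1,\sigma},
\end{equation}
the last one with norm $O(|m-m^0|)$.

The two differentiated fields are
\begin{equation}\label{psi}
\psi=\Phi_{\bar z}=\bar Dv+\bar\beta v^2,\qquad\phi=\Phi_z=Dv+\beta .
\end{equation}
They play the role of the fields $\psi^\pm$ of \cite{HWZ,BIKT2}. The Bogomolny identity reads
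\[
E(u)-4\pi n=\frac12\int|\partial_1u+u\times\partial_2u|^2dx=8\int\frac{|\psi|^2}{(1+|v|^2)^2}\,dx .
\]
By conservation of energy and \eqref{data},
\begin{equation}\label{mass}
\|\psi(t)\|_2\lesssim\eps,\qquad\|\phi(t)\|_2\lesssim1 .
\end{equation}

Equation \eqref{SM} says that $\Phi_t=4i\DD_z\psi$. Written out, this is
\begin{equation}\label{veq}
\partial_tv+\sum_j\dot m_jZ_j=4iD\psi+\cN,\qquad\cN=4i\Gamma_z\psi-iA_tv-\overline{b_t}\,v^2,
\end{equation}
where $\Gamma_z=-2\bar v\phi/(1+|v|^2)$. The connection has no torsion, so $\DD_\mu\Phi_\nu=\DD_\nu\Phi_\mu$. This gives $\DD_{\bar z}\phi=\DD_z\psi$ and $\DD_t\psi=4i\DD_{\bar z}\DD_z\psi$. The last equation is
\begin{equation}\label{psieq}
(i\partial_t-H_m)\psi=F,
\end{equation}
with
\begin{equation}\label{F}
F=(A_t-i\Gamma_t)\psi-4\big[\Gamma_{\bar z}D\psi+\Gamma_z\bar D\psi+(\db\Gamma_z+\Gamma_z\Gamma_{\bar z})\psi\big].
\end{equation}

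\subsection{Recovering the map from $\psi$}
We now choose $m(t)$. Fix $\varphi_1,\dots,\varphi_{2n}\in C_c^\infty$ with $\br{Z_j(m^0),\varphi_l}=\delta_{jl}$. Let $v_0$ be defined by \eqref{defv} with $u=u_0$ and $m=m^0$. Then $\|v_0\|_{W^{1,1}\cap H^N}\lesssim\eps$. We impose
\begin{equation}\label{orth}
\br{v(t),\varphi_l}=e^{-t}\br{v_0,\varphi_l},\qquad l=1,\dots,2n .
\end{equation}
By \eqref{Phi}, the derivative of the left side with respect to $m$ at $(u,m)=(Q,m^0)$ is minus the identity. The implicit function theorem gives a unique $C^1$ curve $m(t)$ near $m^0$ which satisfies \eqref{orth}. It has $m(0)=m^0$, and
\begin{equation}\label{mclose}
|m-m^0|\lesssim\min\big(\delta_0,\|u-Q\|_2+\eps\big),\qquad|v|\lesssim|u-Q|+|m-m^0|\br x^{-1}.
\end{equation}
We use the following notation:
\begin{gather*}
X(t)=\|\psi(t)\|_{W^{1,\infty}}+\eps e^{-t},\qquad Y(t)=\|\psi(t)\|_{W^{1,4}},\\
\gamma(t)=\|v(t)\|_{L^4\cap W^{1,\infty}},\qquad G=|\psi|+|\cB(\bar\Omega\psi)| .
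\end{gather*}

\begin{lemma}\label{recover}
For all sufficiently large $R$, depending only on $Q$,
\begin{gather}
|\dot m|\lesssim X,\qquad\|\cN\|_{4/3}\lesssim X(\gamma+\gamma^2),\label{r1}\\
\gamma\lesssim RY+R^{-1/2}(\|u-Q\|_2+\eps)+X,\label{r2}\\
|\nabla_Av|\lesssim G+\gamma\br x^{-7/4},\label{r3}\\
\Big|\frac d{dt}\|u-Q\|_2^2\Big|\lesssim\int\br x^{-2}|\psi|\,dx .\label{r4}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{coef},
\[
|\cN|\lesssim|v||\phi||\psi|+|\dot m|\big(\br x^{-2}|v|+\br x^{-1}|v|^2\big).
\]
Pair \eqref{veq} with $\varphi_l$, and use \eqref{orth} and \eqref{mass}. This gives $|\dot m|\lesssim X+\delta_0|\dot m|$. Both bounds in \eqref{r1} follow, the second by H\"older's inequality.

For \eqref{r2} we first show that, for compactly supported $f$,
\begin{equation}\label{ell}
\|f\|_4\lesssim\|\bar Df\|_{4/3}+\sum_l|\br{f,\varphi_l}| .
\end{equation}
By \eqref{coef} it suffices to take $m=m^0$. The Sobolev inequality and the boundedness of $\cB$ give
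\[
\|f\|_4\lesssim\|\nabla(\bar\Omega f)\|_{4/3}+\|\nabla(\chi_0f)\|_{4/3}\lesssim\|\bar Df\|_{4/3}+\|\br x^{-3}f\|_{4/3}.
\]
Suppose that $\|f_\nu\|_4=1$ while the right side of \eqref{ell} tends to zero. Then $f_\nu$ is bounded in $W^{1,4/3}_{\rm loc}$, and a subsequence of $\br x^{-3}f_\nu$ converges in $L^{4/3}$. By the last display, the weak limit $f\in L^4$ is not zero. But $\bar Df=0$ and $\br{f,\varphi_l}=0$ for all $l$, which forces $f=0$. This proves \eqref{ell}.

Take a partition of unity $(\omega_p)_{p\in\mathbb Z^2}$ with $|\nabla\omega_p|\lesssim1/R$, where $\omega_p$ is supported in the square $\square_p$ of side $2R$ centered at $Rp$. We arrange that only $\omega_0$ is nonzero on the supports of the $\varphi_l$. Apply \eqref{ell} to $\omega_pv$ and use \eqref{psi}. The quadratic term can be absorbed, since $\|\bar\beta v^2\omega_p\|_{4/3}\lesssim\delta_0\|\omega_pv\|_4$. By H\"older's inequality and \eqref{mclose},
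\[
\|\omega_pv\|_4\lesssim R\|\psi\|_{L^4(\square_p)}+R^{-1/2}\Big(\|u-Q\|_{L^2(\square_p)}+\frac{|m-m^0|}{\br p}\Big)+\delta_{p0}\,\eps e^{-t}.
\]
Taking the $\ell^4$ norm in $p$ bounds $\|v\|_4$ by the right side of \eqref{r2}. Next, $\db v=\psi-(iA_{\bar z}+\bar\beta v)v$. Two applications of interior regularity bound the $W^{2,4}$ norm of $v$ on every unit disc by $C(\|v\|_4+X)$. This proves \eqref{r2}.

For \eqref{r3} we may assume $|z|\ge2R_0$. By \eqref{psi} and \eqref{coef},
\begin{equation}\label{rem}
\db(\bar\Omega v)=\bar\Omega\psi+r,\qquad r=\cO_3v+\cO_2v^2 .
\end{equation}
Since $|r|+|\nabla r|\lesssim\gamma\br x^{-2}$, the formula for the kernel of $\cB$ gives $|\cB r|\lesssim\gamma\br x^{-2}\log(2+|x|)$. As $\partial(\bar\Omega v)=\cB(\bar\Omega\psi)+\cB r$, we obtain \eqref{r3}.

Finally, write \eqref{SM} as $\partial_tu=\partial_1J_1+\partial_2J_2$, where
\[
J_1=u\times\partial_1u-\partial_2u,\qquad J_2=u\times\partial_2u+\partial_1u .
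\]
Then $|J_l|\le4|\psi|$ and $\sum_l\partial_lu\cdot J_l=0$. Hence $\frac d{dt}\|u-Q\|_2^2=2\sum_l\int\partial_lQ\cdot J_l$, which gives \eqref{r4}.
\end{proof}

\section{The Cauchy problem}

\subsection{Local decay estimates}
Our linear estimate gains one derivative and has the same weight in time on both sides. By \eqref{maps} it can therefore absorb the term $(H_m-H)\psi$.

\begin{proposition}\label{LED}
Fix $0<\alpha<1/2$. If $y\in C([0,t_*];L^2)$ solves $(i\partial_t-H)y=f$ with $y(0)=0$, then
\[
\|\br t^\alpha y\|_{L^2(0,t_*;L^{2,-\sigma})}\lesssim\|\br t^\alpha f\|_{L^2(0,t_*;H^{-1,\sigma})}.
\]
\end{proposition}

The proof rests on two lemmas about the resolvent $R(\zeta)=(H-\zeta)^{-1}$. The free resolvent $R_0(\zeta)=(-\Delta-\zeta)^{-1}$ has the kernel $\frac i4H_0^{(1)}(\lambda|x-x'|)$, where $\lambda^2=\zeta$, $\Im\lambda>0$, and $H_0^{(1)}$ is the Hankel function.

\begin{lemma}\label{LAP}
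Uniformly for $0<|\Im\zeta|\le1$, we have $\|R(\zeta)\|_{L^{2,\sigma}\to H^{1,-\sigma}}\lesssim1$.
\end{lemma}

\begin{proof}
Let $f=R(\zeta)g$.

\emph{Case 1: $|\zeta|$ is large.} Pairing the equation with $f$ gives
\[
|\Im\zeta|\|f\|_2^2\le\int|f||g|,\qquad\|\nabla_Af\|_2^2\le|\zeta|\|f\|_2^2+\int|f||g| .
\]
Thus $|\Im\zeta|\|f\|_2\|\nabla_Af\|_2\lesssim|\zeta|^{1/2}\int|f||g|$. Let $n_0$ and $n_1$ be the norms of $f$ and $\nabla_Af$ in $L^{2,-3/4}$. Apply Lemma \ref{morawetz} to $e^{-i\zeta t}f$, for which $M'=2\Im\zeta\,M$. By \eqref{Hm} the potential and the curvature are $O(\br x^{-4})$, so
\[
n_1^2\lesssim n_0(n_0+n_1)+(n_1+|\zeta|^{1/2}n_0)\|g\|_{L^{2,\sigma}}.
\]
Pairing the equation with $\br x^{-3/2}f$ gives $|\zeta|n_0^2\lesssim n_0^2+n_1^2+\|g\|_2^2$. For large $|\zeta|$ these two bounds imply $n_0+n_1\lesssim\|g\|_{L^{2,\sigma}}$.

For bounded $\zeta$, pairing the equation with $\br x^{-2\sigma}f$ gives
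\begin{equation}\label{cacc}
\|f\|_{H^{1,-\sigma}}\lesssim\|f\|_{L^{2,-\sigma}}+\|g\|_2 .
\end{equation}
So it remains to bound $f$ in $L^{2,-\sigma}$.

\emph{Case 2: $\zeta$ is bounded and stays away from $0$.} Away from $[0,\infty)$ the bound follows from $H\ge0$. Otherwise we use the limiting absorption principle of Ikebe and Sait\=o \cite{IS}. It applies to $-\nabla_A^2+V$ with smooth real coefficients such that $|\operatorname{curl}A|+|V|\lesssim\br x^{-1-\mu}$ for some $\mu>0$. For $s>1/2$ it bounds the resolvent from $L^{2,s}$ to $L^{2,-s}$, uniformly for $\Re\zeta$ in a compact subset of $(0,\infty)$ and $0<|\Im\zeta|\le1$.

\emph{Case 3: $\zeta$ is near $0$.} Suppose that the bound fails. Then there are nonreal $\zeta_\nu\to0$ and $f_\nu=R(\zeta_\nu)g_\nu$ with $\|f_\nu\|_{L^{2,-\sigma}}=1$ and $g_\nu\to0$ in $L^{2,\sigma}$. We have
\[
\bar\Omega f_\nu=R_0(\zeta_\nu)h_\nu,\qquad h_\nu=\bar\Omega g_\nu-W^*f_\nu .
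\]
By \eqref{cacc} and \eqref{maps}, we may assume that $h_\nu\rightharpoonup h$ in $L^{2,\sigma}$.

For a constant $c_0$ and all $y$ with $\Im y\ge0$, we have $|\frac i4H_0^{(1)}(y)+\frac1{2\pi}\log y-c_0|\lesssim|y|^{1/8}$. Hence
\[
R_0(\zeta_\nu)h_\nu=\kappa_\nu\int h_\nu+G_0h_\nu+o(1)\quad\text{in }L^{2,-\sigma},\qquad|\kappa_\nu|\to\infty .
\]
Here $G_0$ has the kernel $-\frac1{2\pi}\log|x-x'|$, and is Hilbert--Schmidt from $L^{2,\sigma}$ to $L^{2,-\sigma}$. So $\kappa_\nu\int h_\nu$ is bounded, and $\int h=0$. Along a subsequence, $\bar\Omega f_\nu\to c+G_0h$ in $L^{2,-\sigma}$ for a constant $c$. By Rellich's theorem we may also assume that $f_\nu\to f$ in $L^{2,-\sigma}$. Then $f\ne0$ and $Hf=0$.

The function $G_0h$ is bounded, because $\int h=0$ and
\[
\Big|\log\frac{|x-x'|}{\br x}\Big|\lesssim1+\log\br{x'}+\log_+\frac1{|x-x'|}.
\]
Thus the smooth function $f$ is bounded. For every real cutoff $\omega$,
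\[
\int|\nabla_A(\omega f)|^2+4|\beta|^2|\omega f|^2=\int|\nabla\omega|^2|f|^2 .
\]
In the plane there are cutoffs $\omega\to1$ with $\|\nabla\omega\|_2\to0$. Hence $\beta f=0$. Since $Q$ is not constant, $\beta$ has finitely many zeros. So $f=0$, a contradiction.
\end{proof}

\begin{lemma}\label{holder}
Let $\zeta=\tau+i\kappa$ and $\zeta'=\tau'+i\kappa$, with $0<|\kappa|\le1$. Put $\mu(\tau)=\min(1,|\tau|)$. Then
\[
\|R(\zeta)-R(\zeta')\|_{L^{2,\sigma}\to H^{1,-\sigma}}^2\lesssim\min\Big(1,\frac{|\tau-\tau'|}{\mu(\tau)}\Big).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{LAP} we may assume $|\tau-\tau'|\le\mu(\tau)/2$. We first treat $R_0$. Let $K(\lambda,r)=H_0^{(1)}(\lambda r)$. If $|\lambda|r\lesssim1$, then $|\partial_\lambda K|\lesssim|\lambda|^{-1}$ and $|\partial_\lambda\partial_rK|=|\lambda rK|\lesssim1$. If $|\lambda|r\gtrsim1$, then
\[
|\partial_\lambda^j\partial_r^lK|\lesssim r^j|\lambda|^l(|\lambda|r)^{-1/2},\qquad j,l\in\{0,1\}.
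\]
In both ranges, the differences of $K$ and of $\partial_rK$ between $\lambda$ and $\lambda'$ are bounded by $C\br\lambda|1-\lambda'/\lambda|^{1/2}$. Therefore
\[
\|R_0(\zeta)-R_0(\zeta')\|_{L^1\to W^{1,\infty}}^2\lesssim|\tau-\tau'|/\mu(\tau).
\]

We transfer this to $R$ by a resolvent identity in the manner of Vodev \cite{Vo}. Primes denote evaluation at $\zeta'$. The definition of $W$ gives $R\Omega=(\Omega-RW)R_0$ and $\bar\Omega R'=R_0'(\bar\Omega-W^*R')$. Insert $1=\chi_0+\Omega\bar\Omega$ into $R-R'=(\tau-\tau')RR'$. This gives
\[
R-R'=(\tau-\tau')R\chi_0R'+(\Omega-RW)(R_0-R_0')(\bar\Omega-W^*R').
\]
The claim follows from Lemma \ref{LAP} and \eqref{maps}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{LED}]
By duality, both lemmas also hold for the operator norm from $H^{-1,\sigma}$ to $L^{2,-\sigma}$. Extend $f$ by zero, and extend $y$ as the solution which vanishes for $t<0$. For $0<\kappa\le1$, let $\hat y$ and $\hat f$ be the Fourier transforms in time of $e^{-\kappa t}y$ and $e^{-\kappa t}f$, taken with the kernel $e^{i\tau t}$. Then $\hat y(\tau)=-R(\tau+i\kappa)\hat f(\tau)$.

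By Plancherel's theorem, it suffices to show that this multiplier is bounded on Hilbert space valued $H^\alpha(\R_\tau)$, uniformly in $\kappa$. We use the Gagliardo seminorm. The two lemmas give
\begin{align*}
\|\hat y\|_{H^\alpha}^2&\lesssim\|\hat f\|_{H^\alpha}^2+\iint\min\Big(1,\frac{|\tau-\tau'|}{\mu(\tau)}\Big)\frac{\|\hat f(\tau)\|^2}{|\tau-\tau'|^{1+2\alpha}}\,d\tau'\,d\tau\\
&\lesssim\|\hat f\|_{H^\alpha}^2+\int\mu(\tau)^{-2\alpha}\|\hat f(\tau)\|^2\,d\tau .
\end{align*}
Since $\alpha<1/2$, Hardy's inequality bounds the last integral by $C\|\hat f\|_{H^\alpha}^2$. Now let $\kappa\to0$.
\end{proof}

\subsection{The nonlinear estimates}
Put $\eps_1=\eps^{9/10}$. In addition to \eqref{close}, we make the following bootstrap assumptions on $[0,t_*]$:
\begin{equation}\label{boot}
\begin{gathered}
\|X\|_{L^2(I_T)}\le\eps_1T^{-1/2+10\eta},\qquad\|Y\|_{L^4(I_T)}\le\eps_1T^{-1/4+\eta/2},\\
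X(t)+Y(t)\le\eps_1\br t^{-1/3}.
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{XL1}
\|X\|_{L^1(I_T)}\le\eps_1T^{10\eta}.
\end{equation}

\begin{proposition}\label{decay}
Assume \eqref{close} and \eqref{boot}. Then \eqref{boot} holds with $\eps_1/2$ in place of $\eps_1$, and
\begin{equation}\label{gamma}
\gamma(t)\lesssim\eps^{3/5}\br t^{-1/10}.
\end{equation}
If the assumptions hold for every $t_*$, then $e^{-it\Delta}(\bar\Omega\psi(t))$ converges in $L^2$.
\end{proposition}

\begin{proof}
Throughout the proof, $t\in I_T$.

\emph{Step 1: bounds for the map.} Split the integral in \eqref{r4} at $|x|=T$. By \eqref{mass} it is $O(X\log2T+\eps T^{-1})$. So \eqref{XL1} gives
\begin{equation}\label{L2}
\|u(t)-Q\|_2\lesssim\eps_1^{1/2}T^{6\eta}.
\end{equation}
It is important that this exponent is smaller than the exponent $10\eta$ in \eqref{boot}. Now apply \eqref{r2} with $R=\eps_1^{-1/3}T^{2/9}$. We get $\gamma\lesssim\eps_1^{2/3}T^{-1/9+6\eta}$, which implies \eqref{gamma}.

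The boundedness of $\cB$ and the Sobolev embedding give
\begin{equation}\label{G}
\|G\|_2\lesssim\eps,\qquad\|G\|_4\lesssim Y,\qquad\|G\|_\infty^2\lesssim\|\psi\|_{W^{1,8}}^2\lesssim XY .
\end{equation}
Let $p=\br x^{-7/4}+G$. By \eqref{r3},
\[
|\nabla u|+|\phi|+|\psi|+|\beta|\lesssim p\lesssim1 .
\]
By \eqref{boot}, $XY$ is bounded in $L^1\cap L^\infty(0,t_*)$, so Proposition \ref{energy} applies. The field $\psi$ is linear in $\nabla u$, with coefficients that are smooth functions of $(x,m,u)$ with bounded derivatives. As $\nabla u$ is bounded, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{high}
\|\psi(t)\|_{H^k}\lesssim\|\nabla u(t)\|_{H^k}\lesssim T^{1/2}.
\end{equation}

\emph{Step 2: the nonlinearity.} We claim that
\begin{equation}\label{Fest}
\|F\|_{L^2(I_T;L^1\cap L^2)}\lesssim\eps T^{-1/2+7\eta}.
\end{equation}
Write $\Psi=|\psi|+|\nabla\psi|$. By \eqref{conn} and $\Phi_t=4i\DD_z\psi$,
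\[
|\Gamma_z|+|\Gamma_{\bar z}|\lesssim|v|p,\qquad|\Gamma_t|\lesssim|v|\big(X\br x^{-1}+\Psi\big).
\]
The relation $\DD_{\bar z}\phi=\DD_z\psi$ gives $|\bar D\phi|\lesssim\Psi+p$. Hence
\[
|\db\Gamma_z|\lesssim|\nabla_Av|\,p+|v|(\Psi+p).
\]
Insert these bounds in \eqref{F}, and use \eqref{r3} and $|\psi|\le G$. We get
\[
|F|\lesssim\big(|v|+G+\gamma\br x^{-7/4}\big)\,p\,\Psi+X\big(\br x^{-2}+\br x^{-1}|v|\big)|\psi| .
\]
Since $\|p\|_2\lesssim1$ and $\Psi\lesssim X$, the right side is $O(\eps^{3/5}T^{-1/10}X)$ in $L^2$.

The same bound holds in $L^1$ for every term except $G^2\Psi$ and $|v|G\Psi$. To see this, use $\br x^{-7/4}\in L^{4/3}\cap L^2$ and $\br x^{-1}\in L^4$, together with \eqref{gamma} and \eqref{G}. Next, $\|G^2\Psi\|_1\lesssim\eps Y^2$. For the last term use $|v|\lesssim|u-Q|+\br x^{-1}$, and split $\br x^{-1}$ at $|x|=T^2$. The inner part is $O(T^{6\eta})$ in $L^2$, and the outer part is $O(T^{-1})$ in $L^4$. With \eqref{L2} we obtain
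\[
\||v|G\Psi\|_1\lesssim T^{6\eta}Y^2+\eps T^{-1}Y .
\]
Now \eqref{Fest} follows from \eqref{boot}.

\emph{Step 3: local decay.} We have $\|\psi(0)\|_{L^1\cap H^2}\lesssim\eps$. Let $\psi^\flat$ solve
\[
(i\partial_t+\Delta)\psi^\flat=\bar\Omega F,\qquad\psi^\flat(0)=\bar\Omega\psi(0),
\]
and let $\alpha=\frac12-8\eta$. Lemma \ref{free} with $\nu=7\eta$ gives $\|\br t^\alpha\psi^\flat\|_{L^2L^{2,-\sigma}}\lesssim\eps$. The function $y=\psi-\Omega\psi^\flat-e^{-t}\chi_0\psi(0)$ vanishes at $t=0$. By \eqref{psieq} it solves
\[
(i\partial_t-H)y=(H_m-H)\psi+W\psi^\flat+\chi_0F+e^{-t}(i+H)(\chi_0\psi(0)).
\]
Proposition \ref{LED}, \eqref{maps} and \eqref{Fest} give
\[
\|\br t^\alpha\psi\|_{L^2L^{2,-\sigma}}\lesssim\eps+\delta_0\|\br t^\alpha\psi\|_{L^2L^{2,-\sigma}}.
\]
For small $\delta_0$ we conclude that $\|\psi\|_{L^2(I_T;L^{2,-\sigma})}\lesssim\eps T^{-1/2+8\eta}$.

To gain a derivative we combine \eqref{int1}, \eqref{high} and H\"older's inequality in time. Each such step raises the power of $\eps$ to the exponent $1-\delta$ and costs at most a factor $T^{2\delta}=T^{\eta/2}$. Thus
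\begin{equation}\label{loc}
\|\psi\|_{L^2(I_T;H^{1,-\sigma})}\lesssim\eps^{1-\delta}T^{-1/2+9\eta}.
\end{equation}

\emph{Step 4: global decay.} Both $\bar\Omega\psi$ and $\chi_0\psi$ solve the free Schr\"odinger equation with a source of size $O(|F|+\br x^{-3}\Psi)$. By \eqref{Fest} and \eqref{loc}, Lemma \ref{free} applies to them with $\nu=9\eta$. Since $\psi=\Omega(\bar\Omega\psi)+\chi_0\psi$, one more interpolation gives
\begin{gather*}
\|X\|_{L^2(I_T)}\lesssim\eps^{1-2\delta}T^{-1/2+9\eta+\eta/2}\log2T,\qquad
\|Y\|_{L^4(I_T)}\lesssim\eps^{1-2\delta}T^{-1/4+\eta/2},\\
X+Y\lesssim\eps^{1-2\delta}T^{-2/5+\eta/2}.
\end{gather*}
This improves \eqref{boot} when $\eps$ is small. The convergence of $e^{-it\Delta}(\bar\Omega\psi)$ is the last assertion of Lemma \ref{free}.
\end{proof}

\subsection{The motion of the harmonic map}
The bounds \eqref{r1} and \eqref{XL1} still allow $m(t)$ to drift. To exclude this we test \eqref{veq} against the kernel of $\bar D$, which removes the term $D\psi$. The function $Z_1$ is not in $L^2$, so we subtract from it a free wave with the same tail.

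For $h>0$ and $\tau\in\R$ let
\[
\xi_\tau(z)=\frac1z\Big(1-e^{-|z|^2/(h+4i\tau)}\Big).
\]
Direct computation gives
\begin{equation}\label{xi}
\partial_\tau\xi_\tau=4i\partial\db\xi_\tau,\qquad\|\xi_\tau\|_4\lesssim\br\tau^{-1/4},\qquad\|\db\xi_\tau\|_\infty\lesssim\br\tau^{-1}.
\end{equation}
Frullani's integral gives
\begin{equation}\label{ell2}
\ell(\tau):=\br{\xi_0,\xi_0-\xi_{-\tau}}=\pi\log\Big(1+\frac{2i\tau}h\Big).
\end{equation}
Define the renormalized Gram matrix by
\[
g_{11}(m)=\int\big(|Z_1|^2-|\xi_0|^2\big)dx,\qquad g_{lj}(m)=\br{Z_l,Z_j}\quad\text{for }(l,j)\ne(1,1).
\]
By \eqref{coef}, these integrals converge and are smooth in $m$.

At $m=m^0$, let $Z^\perp=\sum_j\lambda_jZ_j$ be the combination with $\lambda_1=1$ which is orthogonal to $Z_2,\dots,Z_{2n}$. The number
\[
\sum_j\bar\lambda_jg_{1j}(m^0)=g_{11}(m^0)-\|Z^\perp-Z_1\|_2^2
\]
is real, and it equals $\pi\log h$ plus a constant independent of $h$. We fix $h$ so that it equals $\pi$. Then
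\begin{equation}\label{schur}
\sum_j\bar\lambda_jg_{lj}(m^0)=\pi\delta_{l1}.
\end{equation}

\begin{lemma}\label{modeq}
Assume \eqref{close} and \eqref{boot}. For $j=1,\dots,2n$,
\begin{multline}\label{mod}
\int_0^t\sum_lg_{lj}(m)\dot m_l\,ds+\delta_{j1}\int_0^t\ell(t-s)\dot m_1(s)\,ds\\
=\br{v_0,Z_j(m^0)}+\int_0^te_j\,ds+r_j(t),
\end{multline}
where $e_j$ is continuous, $r_j$ is $C^1$, and
\[
\|e_j\|_{L^1(I_T)}\lesssim\eps^{3/2}T^{-1/20},\qquad|r_j(t)|\lesssim\eps^{3/5}\br t^{-1/20}.
\]
\end{lemma}

\begin{proof}
Let $e_j=\br{\cN,Z_j}+\br{v,\partial_tZ_j}$. By \eqref{coef}, $Z_j\in L^4$ and $\nabla_mZ_j\in L^{4/3}$. So \eqref{r1} gives $|e_j|\lesssim X\gamma$, and the bound for $e_j$ follows from \eqref{XL1} and \eqref{gamma}.

For $j\ge2$, pair \eqref{veq} with $Z_j$. Since $\br{D\psi,Z_j}=-\br{\psi,\bar DZ_j}=0$, we get \eqref{mod} with $r_j=-\br{v,Z_j}=O(\gamma)$.

For $j=1$, fix $t$ and put
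\[
\Theta(s)=Z_1(m(s))-\Omega\xi_{s-t},\qquad0\le s\le t .
\]
The tails cancel, so $\Theta(s)\in L^{4/3}\cap H^1$. Write $\xi=\xi_{s-t}$. By \eqref{veq} and \eqref{xi},
\[
\frac d{ds}\br{v,\Theta}=-\sum_l\dot m_l\br{Z_l,\Theta}+e_1+4i\br{\psi,\bar D(\Omega\xi)}-4i\br{\db(\bar\Omega v),\db\xi}.
\]
By \eqref{rem}, the sum of the last two terms is
\[
4i\br{\psi,(\bar D\Omega)\xi}-4i\br{r,\db\xi}=O\big(X\br{t-s}^{-1/4}+\gamma\br{t-s}^{-1}\big).
\]
Next,
\begin{align*}
\br{Z_1,\Theta}&=g_{11}+\ell(t-s)+\br{\xi_0-\bar\Omega Z_1,\xi},\\
\br{Z_l,\Theta}&=g_{l1}-\br{Z_l,\Omega\xi}\qquad(l\ge2).
\end{align*}
In both lines the last term is $O(\br{t-s}^{-1/4})$, by \eqref{coef} and \eqref{xi}. The boundary terms are
\[
\br{v(t),\Theta(t)}=O(\gamma(t)),\qquad\br{v_0,\Theta(0)}=\br{v_0,Z_1(m^0)}+O(\eps\br t^{-1/4}).
\]
Finally, \eqref{boot}, the Cauchy--Schwarz inequality and \eqref{gamma} give
\begin{align*}
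\int_0^t\br{t-s}^{-1/4}X(s)\,ds&\lesssim\eps_1\br t^{-1/4+10\eta},\\
\int_0^t\br{t-s}^{-1}\gamma(s)\,ds&\lesssim\eps^{3/5}\br t^{-1/10}\log(2+t).
\end{align*}
Integrating in $s$ proves \eqref{mod} for $j=1$. The functions $r_j$ are $C^1$ because all other terms in \eqref{mod} are.
\end{proof}

\begin{proposition}\label{moduli}
Assume \eqref{close} and \eqref{boot}. Then $\|\dot m\|_\cZ\lesssim\eps^{3/5}$.
\end{proposition}

\begin{proof}
Let $d(m)$ be a smooth function with $d(m^0)=0$. If $f=f_1+f_2'$, then
\[
d(m)f=\big(d(m)f_1-d(m)'f_2\big)+\big(d(m)f_2\big)' .
\]
We have $|d(m)'|\lesssim X$ and $10\eta<1/20$. So \eqref{XL1} gives
\begin{equation}\label{module}
\|d(m)f\|_\cZ\lesssim\big(\sup_t|m-m^0|+\eps_1\big)\|f\|_\cZ .
\end{equation}
Differentiate \eqref{mod}, using $\ell(0)=0$, and freeze the coefficients at $m^0$. We get
\[
\sum_lg_{lj}(m^0)\dot m_l+\delta_{j1}\,\ell'*\dot m_1=f^j,\qquad\|f^j\|_\cZ\lesssim\eps^{3/5}+\delta_0\|\dot m\|_\cZ .
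\]
Multiply by $\bar\lambda_j$ and sum over $j$. By \eqref{ell2} and \eqref{schur},
\[
\dot m_1(t)+\int_0^t\frac{\dot m_1(s)}{t-s-ih/2}\,ds=\frac1\pi\sum_j\bar\lambda_jf^j(t).
\]
Lemma \ref{volterra} bounds $\|\dot m_1\|_\cZ$ by $C\sum_j\|f^j\|_\cZ$. The matrix $(g_{lj}(m^0))_{l,j\ge2}$ is positive definite, so the equations with $j\ge2$ give the same bound for $\dot m_2,\dots,\dot m_{2n}$. Thus
\[
\|\dot m\|_\cZ\lesssim\eps^{3/5}+\delta_0\|\dot m\|_\cZ .
\]
The norm is finite because $t_*<\infty$, and the claim follows for small $\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Fix $\delta_0$ as required above, and then take $\eps$ small. The bounds \eqref{close} and \eqref{boot} hold for small $t_*$, and the quantities in them depend continuously on $t_*$. Proposition \ref{decay} improves \eqref{boot}. Proposition \ref{moduli} and \eqref{Zint} give
\begin{equation}\label{cauchy}
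|m(t')-m(t)|\lesssim\frac{\eps^{3/5}}{\log(2+t)},\qquad0\le t\le t'\le t_* .
\end{equation}
Also $\|u-Q_m\|_{W^{1,\infty}}\lesssim\gamma$. Hence $\|u-Q\|_\infty\lesssim\eps^{3/5}$, which improves \eqref{close}. So all these bounds hold on the whole interval of existence. By \eqref{high} the solution is global.

By \eqref{cauchy}, $m(t)$ has a limit $m^+$. Set $Q_+=Q_{m^+}$. The map $m\mapsto Q_m$ is Lipschitz into $\dot H^1\cap W^{1,\infty}$, so \eqref{rate} follows from \eqref{gamma} and \eqref{cauchy}.

It remains to consider the energy norm. Identify $T_{Q(\infty)}\Sp^2$ with $\C$, and let $\tilde v=\bar\Omega v$. By \eqref{rem},
\[
\|\db\tilde v-\bar\Omega\psi\|_{L^2\cap L^4}\lesssim\gamma,\qquad\|\nabla\tilde v\|_2\lesssim\eps+\gamma,\qquad\|\nabla\tilde v\|_4\lesssim Y+\gamma .
\]
For $|z|\ge2R_0$, formula \eqref{ext} gives
\[
|\nabla(u-Q_m)-2\nabla\tilde v|\lesssim\big(\br x^{-1}+|v|\big)|\nabla\tilde v|+\br x^{-2}|v| .
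\]
For $|z|\le2R_0$ the left side is $O(\gamma)$. Therefore
\[
\|\nabla(u-Q_m-2\tilde v)\|_2\lesssim Y+\gamma .
\]
This proves \eqref{stab}. Finally, let $y_+$ be the $L^2$ limit of $e^{-it\Delta}(\bar\Omega\psi)$, and define $u_+\in\dot H^1$ by $\db u_+=2y_+$. Since $\|\nabla f\|_2=2\|\db f\|_2$, we have $\|2\tilde v-e^{it\Delta}u_+\|_{\dot H^1}\to0$. This proves \eqref{scat}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
The first estimate follows from \eqref{gamma}. Multiply \eqref{mod} by $\bar\lambda_j$ and sum over $j$. By \eqref{schur},
\begin{equation}\label{last}
\int_0^t\big(\pi+\ell(t-s)\big)\dot m_1(s)\,ds=\br{v_0,Z^\perp}+\int_0^te\,ds+O(\br t^{-1/20}),
\end{equation}
where
\[
e=\sum_j\bar\lambda_j\Big(e_j-\sum_l\big(g_{lj}(m)-g_{lj}(m^0)\big)\dot m_l\Big).
\]
By \eqref{module}, \eqref{cauchy} and Proposition \ref{moduli}, $\|e\|_\cZ\lesssim\eps^{6/5}$ on every interval $[0,t_*]$. So $\int_0^te\,ds$ converges as $t\to\infty$, and its limit is $O(\eps^{6/5})$.

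We claim that
\[
\int_0^t\big(\ell(t-s)-\ell(t)\big)\dot m_1(s)\,ds\to0\qquad\text{as }t\to\infty .
\]
On $[0,t]$ write $\dot m_1=f_1+f_2'$ with the bounds of Proposition \ref{moduli}. The factor $\ell(t-s)-\ell(t)$ is $O(s/t)$ for $s\le t/2$, and it is $O(\log t)$ for $s\ge t/2$. So $f_1$ contributes $O(1/\log t)$. After an integration by parts, $f_2'$ contributes
\[
-\ell(t)f_2(t)+(\ell'*f_2)(t)=O(t^{-1/20}\log t).
\]
This proves the claim. As $\ell(t)=\pi\log t+O(1)$, equation \eqref{last} shows that the limit $\Lambda$ exists and that
\begin{equation}\label{Lambda}
\Lambda=\frac1\pi\br{v_0,Z^\perp}+O(\eps^{6/5}).
\end{equation}
In particular $m_1^+=m_1^0$.

Choose $f\in C_c^\infty$ with $\br{f,Z^\perp}\ne0$, and define $u_0$ by \eqref{defv} with $m=m^0$ and $v=\mu f$. Then \eqref{data} holds with $\eps=O(\mu)$, so $\Lambda\ne0$ for all small $\mu>0$. The $Z_j$ remain linearly independent on the unit disc. Hence
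\[
\|u(t)-Q_+\|_{L^\infty(|x|\le1)}\ge c\,|m_1(t)-m_1^0|-C\gamma(t),
\]
and the last assertion follows from \eqref{gamma}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BIKT1} I. Bejenaru, A. D. Ionescu, C. E. Kenig, D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011), 1443--1506.

\bibitem{BIKT2} I. Bejenaru, A. D. Ionescu, C. E. Kenig, D. Tataru, \emph{Equivariant Schr\"odinger maps in two spatial dimensions}, Duke Math. J. 162 (2013), 1967--2025.

\bibitem{BPT} I. Bejenaru, M. Pillai, D. Tataru, \emph{Near soliton evolution for $2$-equivariant Schr\"odinger maps in two space dimensions}, arXiv:2408.16973.

\bibitem{BT} I. Bejenaru, D. Tataru, \emph{Near soliton evolution for equivariant Schr\"odinger maps in two spatial dimensions}, Mem. Amer. Math. Soc. 228 (2014), no. 1069.

\bibitem{BP} A. A. Belavin, A. M. Polyakov, \emph{Metastable states of two-dimensional isotropic ferromagnets}, JETP Lett. 22 (1975), 245--247.

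\bibitem{CSU} N.-H. Chang, J. Shatah, K. Uhlenbeck, \emph{Schr\"odinger maps}, Comm. Pure Appl. Math. 53 (2000), 590--602.

\bibitem{CH} P.-H. Chung, D. Han, \emph{Nonscattering relative solitary waves below $4\pi$ for two-dimensional Schr\"odinger maps}, arXiv:2612.05966.

\bibitem{DPW} J. D\'avila, M. del Pino, J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020), 345--466.

\bibitem{DW} W. Ding, Y. Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A 44 (2001), 1446--1464.

\bibitem{DS} B. Dodson, P. Smith, \emph{A controlling norm for energy-critical Schr\"odinger maps}, Trans. Amer. Math. Soc. 367 (2015), 7193--7220.

\bibitem{Doi} S. Doi, \emph{On the Cauchy problem for Schr\"odinger type equations and the regularity of solutions}, J. Math. Kyoto Univ. 34 (1994), 319--328.

\bibitem{EW} J. Eells, J. C. Wood, \emph{Restrictions on harmonic maps of surfaces}, Topology 15 (1976), 263--266.

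\bibitem{GKT} S. Gustafson, K. Kang, T.-P. Tsai, \emph{Asymptotic stability of harmonic maps under the Schr\"odinger flow}, Duke Math. J. 145 (2008), 537--583.

\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010), 205--242.

\bibitem{Ha} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982), 255--306.

\bibitem{HWZ} J. Huang, Y. Wang, L. Zhao, \emph{Equivariant Schr\"odinger maps from two dimensional hyperbolic space}, arXiv:1705.00260.

\bibitem{IS} T. Ikebe, Y. Sait\=o, \emph{Limiting absorption method and absolute continuity for the Schr\"odinger operator}, J. Math. Kyoto Univ. 12 (1972), 513--542.

\bibitem{JXYZ} J. Jendrej, J. Xu, X. Yuan, L. Zhao, \emph{Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow}, arXiv:2610.20313.

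\bibitem{Ko} H. Kova\v r\'\i k, \emph{Resolvent expansion and time decay of the wave functions for two-dimensional magnetic Schr\"odinger operators}, Comm. Math. Phys. 337 (2015), 681--726.

\bibitem{LLOS} A. Lawrie, J. L\"uhrmann, S.-J. Oh, S. Shahshahani, \emph{Asymptotic stability of harmonic maps on the hyperbolic plane under the Schr\"odinger maps evolution}, arXiv:1909.06899.

\bibitem{Li} Z. Li, \emph{On global dynamics of Schr\"odinger map flows on hyperbolic planes near harmonic maps}, arXiv:2008.06707.

\bibitem{LSZ} Z. Li, X. Sun, L. Zhao, \emph{Optimal decay and pointwise asymptotics for two dimensional Schr\"odinger maps}, arXiv:2611.37064.

\bibitem{Mc} H. McGahagan, \emph{An approximation scheme for Schr\"odinger maps}, Comm. Partial Differential Equations 32 (2007), 375--400.

\bibitem{MRR} F. Merle, P. Rapha\"el, I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013), 249--365.

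\bibitem{Pe} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014), 69--105.

\bibitem{SU} J. Sacks, K. Uhlenbeck, \emph{The existence of minimal immersions of $2$-spheres}, Ann. of Math. 113 (1981), 1--24.

\bibitem{SSB} P.-L. Sulem, C. Sulem, C. Bardos, \emph{On the continuous limit for a system of classical spins}, Comm. Math. Phys. 107 (1986), 431--454.

\bibitem{Vo} G. Vodev, \emph{Semi-classical resolvent estimates and regions free of resonances}, Math. Nachr. 287 (2014), 825--835.

\bibitem{Wei} X. Wei, \emph{Non-scattering Schr\"odinger maps below the harmonic-map energy}, arXiv:2612.00980.

\bibitem{Yin} Y. Yin, \emph{Construction of infinite time bubble tower solutions for energy critical equivariant Schr\"odinger maps}, arXiv:2610.05075.

\end{thebibliography}

\end{document}
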